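\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\def\E{{\mathbb E}} \def\N{{\mathbb N}} \def\P{{\mathbb P}} \def\Z{{\mathbb Z}}
\def\cE{{\mathcal E}} \def\cG{{\mathcal G}} \def\cR{{\mathcal R}} \def\cS{{\mathcal S}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Coamenability and cospectral radius for percolation clusters}
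\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Bernoulli percolation on nonamenable Cayley graphs, and more generally on nonamenable unimodular transitive graphs. We show that the clusters have cospectral radius one exactly when there is a unique infinite cluster, which answers a question of Pete. This follows from a stronger statement: outside an interval $[-\sigma,\sigma]$, where $\sigma<1$ depends only on the spectral radius of the walk, the spectrum of the associated Markov operator is empty or is one simple eigenvalue. We obtain asymptotics for the connection probability along a random walk which are uniform in the percolation parameter. We also determine the decay rate up to subpolynomial factors, and find the scaling limit at every continuous uniqueness transition. For ergodic insertion tolerant percolations, we prove that uniqueness of the infinite cluster is equivalent to coamenability of the cluster relation.
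\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is to decide when the clusters of a percolation on a nonamenable group are coamenable, and to describe the top of the spectrum of the associated Markov operator. Let $\Gamma$ be an infinite, finitely generated group with Cayley graph $\cG=(V,E)$, and write $o$ for the identity vertex. \emph{Bernoulli percolation} with parameter $p$ is the product measure $\mu_p$ on $\Omega=\{0,1\}^E$ under which each edge is open with probability $p$. The components of the open subgraph are called \emph{clusters}, and we write $u\conn v$ if $u,v$ lie in the same cluster. There are thresholds $p_c\le p_u$ such that the number of infinite clusters is $0$ for $p<p_c$, is infinite for $p_c<p<p_u$, and is $1$ for $p>p_u$ \cite{BS96,HaPe}. If $\Gamma$ is amenable, then by the Burton--Keane theorem there is never more than one infinite cluster \cite{BK,GKN}. By the recent preprint \cite{OAI}, we have $p_c<p_u$ whenever $\Gamma$ is nonamenable.

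Percolation fits into measured group theory as follows \cite{GL}. For $0<p<1$ the action $\Gamma\actson(\Omega,\mu_p)$ is essentially free, and its orbit equivalence relation $\cR$ contains the \emph{cluster relation}
\[\cS=\{(\omega,g\omega):o\conn g^{-1}o\text{ in }\omega\}.\]
The $\cS$-classes inside the orbit of $\omega$ correspond to the clusters of $\omega$, so clusters play the role of cosets. Let $\nu\in\Prob(\Gamma)$ be symmetric with generating support, and let $(X_n)_{n\ge0}$ be the $\nu$-random walk from $o$, independent of $\omega$. Kesten's theorem \cite{Kesten} says that the \emph{spectral radius} $\rho_0=\lim_n\P(X_{2n}=o)^{1/2n}$ is less than $1$ exactly when $\Gamma$ is nonamenable. Its relative version is the \emph{cospectral radius}
\[\rho_p=\lim_{n\to\infty}\P_p(o\conn X_{2n})^{1/2n}.\]
Ab\'ert, Fr\k{a}czyk and Hayes \cite{AFH} proved that this limit also exists almost surely if one conditions on $\omega$. They showed that the essential supremum of the resulting function $\rho^{\cS}_\nu(\omega)$ is $\rho_p$, and that $\rho_p$ is the norm of a Markov operator $\lambda_{\cR/\cS}(\nu)$ on $L^2(\cR/\cS)$. Hayes \cite{Hayes} developed the corresponding notion of coamenability for inclusions of relations, and recorded the following question.

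\begin{question}[Pete, see {\cite[Section 5.1]{Hayes}}]\label{q:Pete}
If there are almost surely infinitely many infinite clusters, is $\rho^{\cS}_\nu(\omega)<1$ almost surely on the event that the cluster of $o$ is infinite?
\end{question}

Exponential decay of $\P_p(o\conn X_n)$ was known at the bottom of the nonuniqueness phase. At $p_c$ it is a lemma of Schramm (see \cite{Kozma} and \cite[Section 3]{Hut}). It also holds when the matrix of connection probabilities is bounded on $\ell^2(V)$, and by \cite{OAI} this is the case slightly above $p_c$. For general groups, the results we know which cover the whole phase give no rate. Lyons and Schramm \cite{LS} proved that every cluster has zero frequency along the walk, and Hutchcroft and Pan \cite{HP} proved that the walk spends a finite time in each cluster. Our first theorem answers Question \ref{q:Pete}. We state our results here for Cayley graphs, and prove them for unimodular transitive graphs.

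\begin{thm}\label{thm:Pete}
Let $\Gamma$ be nonamenable, let $\nu\in\Prob(\Gamma)$ be symmetric with generating support, and let $0<p<1$. The following are equivalent:
\begin{enumerate}[(i)]
\item there is $\mu_p$-almost surely exactly one infinite cluster,
\item $\cS$ is coamenable in $\cR$,
\item $\rho_p=1$.
\end{enumerate}
In particular, if there are infinitely many infinite clusters, then $\rho^{\cS}_\nu\le\rho_p<1$ almost everywhere, and $\P_p(o\conn X_n)\le\rho_p^n$ for all $n$.
\end{thm}

Thus the threshold $\inf\{p:\rho_p=1\}$ (cf.\ \cite[Section 5]{AFH}) is $p_u$. We deduce Theorem \ref{thm:Pete} from our main result, which says that only one point of the spectrum can come near $1$.

\begin{thm}\label{thm:main}
Let $\Gamma,\nu$ be as in Theorem \ref{thm:Pete}, and set $\sigma=\big((7+\rho_0^2)/8\big)^{1/2}<1$. For every $0<p<1$, the spectrum of $\lambda_{\cR/\cS}(\nu)$ outside $[-\sigma,\sigma]$ is either empty or consists of the simple eigenvalue $\rho_p$. Consequently there is an $A_p\in[0,1]$, which is positive if $\rho_p>\sigma$, such that
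\[\big|\P_p(o\conn X_n)-A_p\rho_p^n\big|\le\sigma^n\quad\text{for all }n\ge0.\]
\end{thm}

The error bound depends neither on $p$ nor on the Cayley graph, so it stays valid as $p$ passes through $p_u$. We can also locate $\rho_p$ in terms of the density of contacts between infinite clusters. For simple random walk, set
\[\kappa_p=\P_p(o\text{ and }X_1\text{ lie in distinct infinite clusters}).\]

\begin{thm}\label{thm:rate}
Let $\Gamma$ be nonamenable, let $(X_n)_n$ be simple random walk, and let $J\subseteq(p_c,1)$ be compact. There is a $c>0$, and for each $\varepsilon\in(0,1)$ a $C_\varepsilon<\infty$, such that
\[\frac{c\,\kappa_p}{\log(2/\kappa_p)}\le1-\rho_p\le C_\varepsilon\,\kappa_p^{1-\varepsilon}\quad\text{for all }p\in J,\]
where the left side is read as $0$ if $\kappa_p=0$.
\end{thm}

At $p_u$ itself, there is a unique infinite cluster for nonamenable planar Cayley graphs \cite{BS01}, but not for Kazhdan groups \cite{LS} or nonamenable products \cite{Peres}; see \cite{HP} for more examples. The cospectral radius detects this difference, and in the first case the near-critical behavior has the same form on every graph. Let $\theta(p)$ be the probability that the cluster of $o$ is infinite.

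\begin{cor}\label{cor:pu}
Let $\Gamma,\nu$ be as in Theorem \ref{thm:Pete}. The function $p\mapsto\rho_p$ is continuous at $p_u$ if and only if there is a unique infinite cluster at $p_u$. In that case, for every $t>0$,
\[\lim_{p\uparrow p_u}\P_p\big(o\conn X_{\lfloor t/(1-\rho_p)\rfloor}\big)=\theta(p_u)^2e^{-t}.\]
\end{cor}

The proofs of Theorems \ref{thm:Pete} and \ref{thm:main} use only two properties of $\mu_p$: insertion tolerance, and a spectral gap for $\Gamma\actson(\Omega,\mu_p)$. Without the second property we still have the following.

\begin{thm}\label{thm:BK}
Let $\Gamma$ be nonamenable, and let $\mu$ be an invariant, ergodic, insertion tolerant probability measure on $\Omega$ for which the action is essentially free. Then $\cS$ is coamenable in $\cR$ if and only if there is almost surely exactly one infinite cluster.
\end{thm}

When $\Gamma$ is amenable every subrelation of $\cR$ is coamenable. So Theorem \ref{thm:BK} says that the Burton--Keane theorem remains true with amenability of the group weakened to coamenability of the clusters, and that this weaker hypothesis is also necessary. Applying our methods to the random-cluster model gives a dichotomy for the Ising and Potts models.

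\begin{cor}\label{cor:Potts}
Let $\Gamma$ be nonamenable. For every integer $q\ge2$ and every positive temperature, the action of $\Gamma$ on the free Gibbs state of the ferromagnetic $q$-state Potts model on $\cG$ either is nonergodic or has spectral gap.
\end{cor}

The proof of Theorem \ref{thm:main} has two parts. First, we show that $\Gamma$ acts amenably on \emph{pairs of distinct clusters}, however large the individual clusters are. For this we use the mass transport from the last step of Tim\'ar's proof of cluster repulsion \cite{Timar}, which needs only insertion tolerance. The cluster relation thus resembles a subgroup whose distinct conjugates have amenable intersection. Spectral gap properties of such subgroups were studied by Bekka and Kalantar \cite{BeKa}.

Second, suppose that the spectral subspace near $1$ has dimension at least two. As in proofs of Cheeger's inequality, passing to positive and negative parts gives two disjointly supported functions of small energy. Their fiberwise tensor product lives on pairs of distinct clusters and, once normalized, has small energy too. By the first part it must be small. On the other hand, the spectral gap of the Bernoulli action forces both functions to have nearly constant fiberwise norm, and then their product is not small.

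We do not treat nonunimodular graphs, and Theorem \ref{thm:rate} leaves open how fast the gap can close. Planar duality suggests the following.

\begin{problem}
If $\Gamma$ is finitely presented, one-ended and nonamenable, is there a $c>0$ with $1-\rho_p\ge c(p_u-p)^2$ for all $p<p_u$?
\end{problem}

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation and recalls the background we need. Section \ref{sec:abstract} contains the operator-theoretic part of the argument, which makes no reference to percolation. In Section \ref{sec:pairs} we study pairs of clusters, and prove Theorems \ref{thm:Pete}, \ref{thm:main}, \ref{thm:BK} and Corollary \ref{cor:pu}. Theorem \ref{thm:rate} is proved in Section \ref{sec:rate}, and Corollary \ref{cor:Potts} in Section \ref{sec:Potts}.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Bundles and notational conventions}
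Let $\Gamma$ be a locally compact, second countable group. A \emph{$\Gamma$-space} is a standard $\sigma$-finite measure space $Z$ with a measure-preserving Borel action of $\Gamma$. Its Koopman representation $(\pi_Z(g)f)(z)=f(g^{-1}z)$ on $L^2(Z)$ is strongly continuous. We use real scalars until Section \ref{sec:Potts}; complexifying changes neither norms nor spectral multiplicities. For a symmetric $\nu\in\Prob(\Gamma)$, the operator $\pi_Z(\nu)=\int\pi_Z(g)\,d\nu(g)$ is a self-adjoint contraction which preserves nonnegative functions. The \emph{energy} of $f\in L^2(Z)$ is
\[\cE(f)=\ip{(1-\pi_Z(\nu))f,f}=\frac12\int\|\pi_Z(g)f-f\|^2\,d\nu(g).\]
We call $\nu$ \emph{generating} if its support generates a dense subgroup. In that case $\cE(f)=0$ exactly when $f$ is invariant. If $(\Omega,\mu)$ is a $\Gamma$-space of measure one, then $\pi^0_\Omega$ denotes the restriction of $\pi_\Omega$ to the functions of mean zero.

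\begin{defn}
Let $(\Omega,\mu)$ be a $\Gamma$-space of measure one. A \emph{bundle} over $\Omega$ is a standard Borel space $Y$ with a Borel $\Gamma$-action and an equivariant Borel map $Y\to\Omega$ whose fibers $Y_\omega$ are countable. It is a $\Gamma$-space under the measure $B\mapsto\int|B\cap Y_\omega|\,d\mu(\omega)$. For $f\in L^2(Y)$, we write $f_\omega\in\ell^2(Y_\omega)$ for the restriction of $f$ to $Y_\omega$. We let $Y^{(2)}$ be the bundle with fibers
\[Y^{(2)}_\omega=\{(y,y')\in Y_\omega\times Y_\omega:y\ne y'\}.\]
We say that $Y$ is \emph{coamenable} if there are $f_n\in L^2(Y)$ with $\|(f_n)_\omega\|=1$ almost everywhere and $\|\pi_Y(g)f_n-f_n\|\to0$ for all $g\in\Gamma$.
\end{defn}

Suppose that $\Gamma$ is countable and acts ergodically on $\Omega$ with orbit relation $\cR$, and that $\cS\le\cR$. Then $\cR/\cS$ is a bundle, whose fiber over $\omega$ is the set of $\cS$-classes in the orbit of $\omega$. Its Koopman representation is $\lambda_{\cR/\cS}|_\Gamma$. By \cite[Theorem 1.1]{Hayes}, this bundle is coamenable if and only if $\cS$ is coamenable in $\cR$.

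\subsection{Background on percolation}\label{sec:perc}
Except in Section \ref{sec:abstract}, we work from now on in the following setting. The graph $\cG=(V,E)$ is connected, locally finite and nonamenable, with degree $d$, root $o$ and graph metric $d_{\cG}$. The group $\Gamma\le\Aut(\cG)$ is closed, transitive and unimodular. This includes a nonamenable group acting on its Cayley graph. Unimodularity gives the \emph{mass-transport principle} \cite{BLPS}: if $F\colon V\times V\to[0,\infty]$ is invariant under the diagonal action, then $\sum_vF(o,v)=\sum_vF(v,o)$.

Let $\lambda$ be the representation of $\Gamma$ on $\ell^2(V)$, and set $\rho_0=\rho_0(\nu)=\|\lambda(\nu)\|$. The group $\Gamma$ is nonamenable \cite{SW}, and $\lambda$ is contained in its regular representation. Hence $\rho_0(\nu)<1$ for every symmetric generating $\nu$ \cite{Kesten,DG}. The $\nu$-random walk is $X_n=g_1\cdots g_no$, where the $g_i$ are independent with law $\nu$. Simple random walk corresponds to normalized Haar measure on $\{g:go\text{ is adjacent to }o\}$, which is symmetric and generating.

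An \emph{invariant percolation} is a $\Gamma$-invariant probability measure $\mu$ on $\Omega=\{0,1\}^E$. We identify $\omega\in\Omega$ with its set of open edges, and regard clusters as sets of vertices. We write $K_v$ for the cluster of $v$ and $d_\omega$ for distance in the open subgraph. We say that $\mu$ is \emph{insertion tolerant} if, for every finite $F\subseteq E$, the law of $\omega\cup F$ is absolutely continuous with respect to $\mu$. This holds for $\mu_p$ when $p>0$. The \emph{cluster bundle} is
\[Y=\{(\omega,C):C\text{ is a cluster of }\omega\},\qquad g(\omega,C)=(g\omega,gC).\]
It is standard Borel, since a cluster can be named by its first vertex in an enumeration of $V$. For a Cayley graph and an essentially free action, $(\omega,[g\omega]_{\cS})\mapsto(\omega,K_{g^{-1}o})$ is an isomorphism of bundles $\cR/\cS\to Y$. We therefore work with $Y$, and never need freeness.

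\begin{thm}[Lyons--Schramm, Theorem 3.3 of \cite{LS}]\label{thm:LS}
Let $\mu$ be an insertion tolerant invariant percolation, and let $B\subseteq Y$ be Borel and $\Gamma$-invariant. Then for almost every $\omega$, either $(\omega,C)\in B$ for all infinite clusters $C$, or $(\omega,C)\notin B$ for all infinite clusters $C$.
\end{thm}

Define the unit vector $\xi\in L^2(Y)$ by $\xi(\omega,C)=1_{o\in C}$. Then $(\pi_Y(\nu)^n\xi)(\omega,C)=\P(X_n\in C)$, and so
\begin{equation}\label{eqn:coefficient}
\P(o\conn X_n)=\ip{\pi_Y(\nu)^n\xi,\xi}.
\end{equation}
If $\nu$ is symmetric and generating, then for each $v\in V$ there is a $k$ with $\P(X_k=v)>0$, and
\begin{equation}\label{eqn:domination}
1_{v\in C}\le\P(X_k=v)^{-1}(\pi_Y(\nu)^k\xi)(\omega,C).
\end{equation}
Thus $\|\pi_Y(\nu)^nf\|=O(\|\pi_Y(\nu)^n\xi\|)$ whenever $f$ is bounded and supported on the clusters meeting a fixed finite set. Such $f$ are dense, so the spectral theorem gives $\|\pi_Y(\nu)\|=\lim_n\P(o\conn X_{2n})^{1/2n}$, as in \cite{AFH}. For $\mu=\mu_p$ this number is $\rho_p$.

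\subsection{Generalities on amenable actions}
Amenable actions have Koopman representations which are weakly contained in the regular representation \cite{Kuhn,AD}. We use the following concrete form of this fact.

\begin{defn}
A \emph{Reiter family} on a $\Gamma$-space $Z$ consists of Borel maps $z\mapsto m^n_{v,z}\in\Prob(V)$, for $v\in V$ and $n\in\N$, defined on an invariant conull set and satisfying there
\[m^n_{gv,gz}=g_*m^n_{v,z},\qquad\lim_{n\to\infty}\|m^n_{v,z}-m^n_{v',z}\|_1=0\qquad\text{for all }g\in\Gamma,\ v,v'\in V.\]
\end{defn}

\begin{lem}\label{lem:tempered}
If $Z$ has a Reiter family, then $\|\pi_Z(\nu)\|\le\rho_0(\nu)$ for every $\nu\in\Prob(\Gamma)$.
\end{lem}

\begin{proof}
It suffices to bound $\ip{\pi_Z(\nu)f,f'}$ for nonnegative unit vectors $f,f'$. Define a unit vector $F_n\in\ell^2(V)$ by $F_n(u)=(\int f(z)^2m^n_{o,z}(u)\,dz)^{1/2}$, and define $F_n'$ from $f'$ in the same way. By equivariance, $F_n(g^{-1}u)^2=\int f(g^{-1}z)^2m^n_{go,z}(u)\,dz$. The Cauchy--Schwarz inequality gives
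\[\ip{\lambda(g)F_n,F'_n}\ge\int f(g^{-1}z)f'(z)\sum_{u\in V}\sqrt{m^n_{go,z}(u)\,m^n_{o,z}(u)}\,dz.\]
The inner sum is at most $1$ and tends to $1$. Integrating against $\nu$ and using dominated convergence, we obtain $\rho_0(\nu)\ge\ip{\pi_Z(\nu)f,f'}$.
\end{proof}

The next consequence is well known (see e.g.\ \cite[Section 3]{Hut}).

\begin{cor}\label{cor:iid}
If $\mu$ is an equivariant factor of independent, identically distributed edge labels, then $\|\pi^0_\Omega(\nu)\|\le\rho_0(\nu)$ for every $\nu\in\Prob(\Gamma)$.
\end{cor}

\begin{proof}
We may take the labels to be uniform on $[0,1]$. Fix an orthonormal basis $(b_j)_{j\ge0}$ of $L^2[0,1]$ with $b_0=1$. The products $\prod_eb_{j(e)}(x_e)$, for nonzero finitely supported $j\colon E\to\N\cup\{0\}$, form an orthonormal basis of the mean zero functions of the labels. So $\pi^0_\Omega$ embeds in $\pi_Z$, where $Z$ is the countable set of such $j$. We get a Reiter family on $Z$ by letting $m^n_{v,j}$ be uniform on the vertices incident to the support of $j$.
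\end{proof}

\section{Bundles with a spectral gap on pairs}\label{sec:abstract}

In this section $\Gamma$ is any locally compact, second countable group, $Y$ is any bundle over $(\Omega,\mu)$, and $\nu\in\Prob(\Gamma)$ is symmetric. In particular, the results apply to $Y=\cR/\cS$ for any inclusion of relations.

The fiberwise tensor product of two elements of $L^2(Y)$ need not be square integrable, so we normalize it. For vectors $u,v$ in a real Hilbert space, set
\[u\odot v=\frac{u\otimes v}{\max(\|u\|,\|v\|)},\qquad0\odot0=0.\]
Note that $\|u\odot v\|=\min(\|u\|,\|v\|)$.

\begin{lem}\label{lem:Lipschitz}
For all $u,v,u',v'$ we have $\|u\odot v-u'\odot v'\|^2\le\|u-u'\|^2+\|v-v'\|^2$.
\end{lem}

\begin{proof}
Let $a,b,a',b'$ be the norms of $u,v,u',v'$, and set $m=\min(a,b)$, $m'=\min(a',b')$. Choose $s,t\in[-1,1]$ with $\ip{u,u'}=saa'$ and $\ip{v,v'}=tbb'$. The left side is $(m-m')^2+2mm'(1-st)$, and the right side is
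\[(a-a')^2+(b-b')^2+2aa'(1-s)+2bb'(1-t).\]
Now use that $|m-m'|\le\max(|a-a'|,|b-b'|)$, that $mm'\le\min(aa',bb')$, and that $1-st\le(1-s)+(1-t)$.
\end{proof}

For $f,f'\in L^2(Y)$, let $f\odot f'\in L^2(Y^{(2)})$ be the function whose fiber over $\omega$ is the restriction of $f_\omega\odot f'_\omega\in\ell^2(Y_\omega\times Y_\omega)$ to the complement of the diagonal. Let $N_f\in L^2(\Omega)$ be given by $N_f(\omega)=\|f_\omega\|$. Both operations commute with $\Gamma$. So Lemma \ref{lem:Lipschitz} and the reverse triangle inequality, applied in each fiber, give
\begin{equation}\label{eqn:energy}
\cE(f\odot f')\le\cE(f)+\cE(f'),\qquad\cE(N_f)\le\cE(f).
\end{equation}

We first show that a spectral gap on pairs leaves only one way for a bundle to be coamenable.

\begin{prop}\label{prop:coamenable}
If $\|\pi_{Y^{(2)}}(\nu)\|<1$ and $Y$ is coamenable, then $L^2(Y)$ has a nonzero invariant vector.
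\end{prop}

\begin{proof}
Set $\delta=1-\|\pi_{Y^{(2)}}(\nu)\|$, and let $(f_n)_n$ witness coamenability. Then $\cE(f_n)\to0$ by dominated convergence. Since the fibers of each $f_n$ are unit vectors, \eqref{eqn:energy} yields
\[1-\ip{f_n^2,f_k^2}=\|f_n\odot f_k\|^2\le\delta^{-1}(\cE(f_n)+\cE(f_k)).\]
We have $|f_n|\le1$, so $\|f_n^2\|\le1$. Thus $(f_n^2)_n$ is a Cauchy sequence in $L^2(Y)$, and its limit has norm one. The limit is invariant because $\|\pi_Y(g)f_n^2-f_n^2\|\le2\|\pi_Y(g)f_n-f_n\|$.
\end{proof}

If the base also has a spectral gap, then we can control the spectrum in a fixed neighborhood of $1$.

\begin{thm}\label{thm:rank one}
Let $\delta>0$, and suppose that
\begin{equation}\label{eqn:two gaps}
\cE(a)\ge\delta\Var(a)\ \text{ for all }a\in L^2(\Omega),\qquad\cE(w)\ge\delta\|w\|^2\ \text{ for all }w\in L^2(Y^{(2)}).
\end{equation}
Then the spectral projection of $\pi_Y(\nu)$ for the interval $(1-\delta/8,1]$ has rank at most one.
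\end{thm}

\begin{proof}
Set $Q(h)=\frac\delta8\|h\|^2-\cE(h)$. If the rank is at least two, then $Q$ is positive definite on some two-dimensional subspace $H\subseteq L^2(Y)$. Writing $h_\pm$ for the positive and negative parts of $h$, we have
\[Q(h_+)+Q(h_-)=Q(h)+2\ip{\pi_Y(\nu)h_+,h_-}\ge Q(h).\]
The function $h\mapsto Q(h_+)-Q(h_-)$ is continuous and odd on the unit circle of $H$, so it vanishes at some $h$. For this $h$, both $Q(h_+)$ and $Q(h_-)$ are positive. Normalizing $h_+$ and $h_-$, we obtain unit vectors $f,f'$ with disjoint supports and with $\cE(f),\cE(f')<\delta/8$.

Set $a=N_f$ and $b=N_{f'}$. These are nonnegative unit vectors in $L^2(\Omega)$. By \eqref{eqn:energy} and \eqref{eqn:two gaps} their variances are less than $1/8$, so their means are greater than $\sqrt{7/8}$. Therefore
\[\ip{a,b}\ge\int a\,d\mu\int b\,d\mu-\sqrt{\Var(a)\Var(b)}>\frac78-\frac18=\frac34.\]
Since $f,f'$ have disjoint supports, $f_\omega\odot f'_\omega$ vanishes on the diagonal. Hence
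\[\|\min(a,b)\|^2=\|f\odot f'\|^2\le\delta^{-1}(\cE(f)+\cE(f'))<\frac14.\]
As $\|\max(a,b)\|^2\le2$, this gives
\[\ip{a,b}=\ip{\min(a,b),\max(a,b)}<\frac{\sqrt2}{2}<\frac34,\]
which is a contradiction.
\end{proof}

\begin{cor}\label{cor:one eigenvalue}
Suppose that $\|\pi^0_\Omega(\nu)\|\le r$ and $\|\pi_{Y^{(2)}}(\nu)\|\le r$ for some $r<1$. Set $\sigma=((7+r^2)/8)^{1/2}$ and $\rho=\|\pi_Y(\nu)\|$. If $\rho>\sigma$, then there is a nonnegative unit vector $\psi\in L^2(Y)$ with $\pi_Y(\nu)\psi=\rho\psi$, such that the restriction of $\pi_Y(\nu)$ to $\psi^\perp$ has norm at most $\sigma$.
\end{cor}

\begin{proof}
The measure $\nu*\nu$ satisfies \eqref{eqn:two gaps} with $\delta=1-r^2$, and $1-\delta/8=\sigma^2$. So the spectral projection of $\pi_Y(\nu)$ for $\{t:|t|>\sigma\}$ has rank at most one. If $\rho>\sigma$, its range is spanned by a unit eigenvector $\phi$ with eigenvalue $\pm\rho$. Set $\psi=|\phi|$. Then $\ip{\pi_Y(\nu)\psi,\psi}\ge|\ip{\pi_Y(\nu)\phi,\phi}|=\rho$. Thus $\psi$ is an eigenvector with eigenvalue $\rho$, and it spans the same line.
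\end{proof}

\section{Coamenability and uniqueness of the infinite cluster}\label{sec:pairs}

We return to the setting of Section \ref{sec:perc}, and $Y$ is again the cluster bundle.

\subsection{Amenability of the action on pairs of clusters}
For distinct clusters $C,D$, let
\[T(C,D)=\{x\in C:d_{\cG}(x,D)=d_{\cG}(C,D)\}\]
be the nonempty set of points of $C$ closest to $D$. The next lemma says that this set grows at most quadratically in the intrinsic metric of $C$. The transport in its proof is adapted from the proof of \cite[Theorem 1.1]{Timar}.

\begin{lem}\label{lem:growth}
Let $\mu$ be an insertion tolerant invariant percolation. Almost surely, for all distinct clusters $C,D$ and all $x_0\in C$,
\[\sum_{x\in T(C,D)}(1+d_\omega(x,x_0))^{-2}<\infty.\]
\end{lem}

\begin{proof}
Say that $v$ \emph{separates} $x$ from $y$ in $\omega$ if $x\conn y$ and every open path from $x$ to $y$ visits $v$. We allow $v\in\{x,y\}$. For $k\in\N$, set
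\[M_k(\omega,x,v)=(1+d_\omega(x,v))^{-2}\,\big|\{y:d_{\cG}(x,y)=k\text{ and }v\text{ separates }x\text{ from }y\}\big|.\]
The vertices separating $x$ from $y$ all lie on one shortest open path from $x$ to $y$, so they have distinct $d_\omega$-distances from $x$. Hence $\sum_vM_k(\omega,x,v)\le2d^k$. By the mass-transport principle, almost surely $\sum_xM_k(\omega,x,v)<\infty$ for all $k$ and $v$. By insertion tolerance, almost every $\omega$ satisfies
\begin{equation}\label{eqn:finite mass}
\sum_xM_k(\omega\cup F,x,v)<\infty\quad\text{for all }k\in\N,\ v\in V\text{ and finite }F\subseteq E.
\end{equation}

Fix such an $\omega$ and distinct clusters $C,D$, and set $k=d_{\cG}(C,D)$. Convergence of the series does not depend on $x_0$, so we may assume that $x_0\in T(C,D)$. Let $F$ be the set of edges of a path of length $k$ from $x_0$ to $D$. This path meets $C$ only at $x_0$. Thus its first edge is the only edge of $\omega\cup F$ which leaves $C$.

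Given $x\in T(C,D)$, choose $y\in D$ with $d_{\cG}(x,y)=k$. Then $x_0$ separates $x$ from $y$ in $\omega\cup F$, and so $M_k(\omega\cup F,x,x_0)\ge(1+d_\omega(x,x_0))^{-2}$. The lemma now follows from \eqref{eqn:finite mass}.
\end{proof}

\begin{prop}\label{prop:pairs}
If $\mu$ is an insertion tolerant invariant percolation, then $Y^{(2)}$ has a Reiter family. In particular, $\|\pi_{Y^{(2)}}(\nu)\|\le\rho_0(\nu)$ for every $\nu\in\Prob(\Gamma)$.
\end{prop}

\begin{proof}
The set of $\omega$ satisfying the conclusion of Lemma \ref{lem:growth} is Borel, invariant and conull. Let $z=(\omega,C,D)\in Y^{(2)}$ with $\omega$ in this set. For $v\in V$, let $C_v$ be the finite set of points of $C$ which are $d_{\cG}$-closest to $v$. Let $m^n_{v,z}$ be the probability measure on $T(C,D)$ proportional to
\[x\mapsto\exp(-d_\omega(x,C_v)/n).\]
These weights are summable by Lemma \ref{lem:growth}, and the construction is Borel and equivariant. Given $v,v'\in V$, let $R<\infty$ be the $d_\omega$-diameter of $C_v\cup C_{v'}$. Then $|d_\omega(x,C_v)-d_\omega(x,C_{v'})|\le R$ for all $x\in C$. So the ratio of $m^n_{v,z}$ to $m^n_{v',z}$ lies between $e^{-2R/n}$ and $e^{2R/n}$, and
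\[\|m^n_{v,z}-m^n_{v',z}\|_1\le e^{2R/n}-1\to0.\]
The last assertion follows from Lemma \ref{lem:tempered}.
\end{proof}

\subsection{Proofs of the main results}
The following contains Theorem \ref{thm:BK}.

\begin{thm}\label{thm:general BK}
Let $\mu$ be an ergodic, insertion tolerant invariant percolation. The following are equivalent:
\begin{enumerate}[(i)]
\item there is almost surely exactly one infinite cluster, \label{item:unique}
\item $Y$ is coamenable, \label{item:coamenable}
\item $L^2(Y)$ has a nonzero invariant vector. \label{item:vector}
\end{enumerate}
\end{thm}

\begin{proof}
(\ref{item:unique}) implies (\ref{item:coamenable}): The function $(\omega,C)\mapsto1_{|C|=\infty}$ is invariant, and its fibers are unit vectors.

(\ref{item:coamenable}) implies (\ref{item:vector}): Apply Propositions \ref{prop:pairs} and \ref{prop:coamenable} with any symmetric generating $\nu$.

(\ref{item:vector}) implies (\ref{item:unique}): An invariant vector has a strictly invariant Borel representative $\psi$ (see \cite[Appendix B]{Zimmer}). For small $t>0$, the invariant set $B=\{|\psi|>t\}$ has finite, positive measure. By ergodicity, almost every $\omega$ has a finite, nonzero number of clusters in $B$. The union of the finite ones among them is an invariant random finite subset of the infinite transitive graph $\cG$, and is therefore empty.

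So $B$ contains an infinite cluster, and by Theorem \ref{thm:LS} it contains all of them. Thus the number of infinite clusters is finite and nonzero, and by ergodicity it is almost surely constant. If it were at least two, opening a suitable finite set of edges would lower it with positive probability. This would contradict insertion tolerance.
\end{proof}

\begin{thm}\label{thm:general main}
Let $\mu$ be an insertion tolerant invariant percolation, and let $\nu\in\Prob(\Gamma)$ be symmetric. Suppose that $r=\max(\rho_0(\nu),\|\pi^0_\Omega(\nu)\|)<1$. Set $\sigma=((7+r^2)/8)^{1/2}$ and $\rho=\|\pi_Y(\nu)\|$.
\begin{enumerate}[(i)]
\item The spectrum of $\pi_Y(\nu)$ outside $[-\sigma,\sigma]$ is empty or consists of the simple eigenvalue $\rho$. \label{item:spectrum}
\item There is an $A\in[0,1]$ with $|\P(o\conn X_n)-A\rho^n|\le\sigma^n$ for all $n\ge0$. If $\nu$ is generating and $\rho>\sigma$, then $A>0$. \label{item:expansion}
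\item If $\nu$ is generating, then $\rho=1$ if and only if there is almost surely exactly one infinite cluster. In that case $A=\mu(|K_o|=\infty)^2$. \label{item:one}
\end{enumerate}
\end{thm}

\begin{proof}
(\ref{item:spectrum}): Combine Proposition \ref{prop:pairs} with Corollary \ref{cor:one eigenvalue}.

(\ref{item:expansion}): If $\rho\le\sigma$, take $A=0$. Otherwise, let $\psi$ be as in Corollary \ref{cor:one eigenvalue}, and take $A=\ip{\xi,\psi}^2$. In both cases the estimate follows from \eqref{eqn:coefficient}. Since $\psi$ is nonnegative and nonzero, it has positive inner product with $(\omega,C)\mapsto1_{v\in C}$ for some $v$. If $\nu$ is generating, then \eqref{eqn:domination} gives a $k$ with $\rho^k\ip{\xi,\psi}=\ip{\pi_Y(\nu)^k\xi,\psi}>0$.

(\ref{item:one}): Since $r<1$, the measure $\mu$ is ergodic. If $\rho=1$, then $\cE(\psi)=0$. So $\psi$ is invariant, and Theorem \ref{thm:general BK} applies. Conversely, if there is exactly one infinite cluster, then $1_{|C|=\infty}$ is an invariant unit vector. Hence $\rho=1$ and $\psi=1_{|C|=\infty}$, which gives the value of $A$.
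\end{proof}

By Corollary \ref{cor:iid}, for Bernoulli percolation we have $r=\rho_0$. So Theorems \ref{thm:Pete} and \ref{thm:main} follow from Theorems \ref{thm:general BK} and \ref{thm:general main}. Since infinitely many infinite clusters can occur only on a nonamenable group, this answers Question \ref{q:Pete}.

The estimate in (\ref{item:expansion}) does not require $\nu$ to be generating. Thus for Bernoulli percolation on a Cayley graph, and any symmetric $\nu$ which generates a nonamenable subgroup, $\P_p(o\conn X_n)$ either has a positive limit or decays exponentially.

\begin{proof}[Proof of Corollary \ref{cor:pu}]
By Theorem \ref{thm:general main}, we have $\rho_p<1$ for $p<p_u$ and $\rho_p=1$ for $p>p_u$. If there is not a unique infinite cluster at $p_u$, then $p_u<1$ and $\rho_{p_u}<1$, so $\rho_p$ is discontinuous at $p_u$.

Suppose that there is a unique infinite cluster at $p_u$. Set $\theta=\theta(p_u)>0$ and $t_n(p)=\P_p(o\conn X_n)$, so that $\rho_{p_u}=1$ and $|t_n(p_u)-\theta^2|\le\sigma^n$. Each $\P_p(o\conn v)$ is a supremum of continuous increasing functions of $p$, so each $t_n$ is left continuous. Since $\rho_p^n\ge t_n(p)$, for all large $n$ we have
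\[\liminf_{p\uparrow p_u}\rho_p\ge(\theta^2-\sigma^n)^{1/n}.\]
Letting $n\to\infty$ shows that $\rho_p\to1$ as $p\uparrow p_u$. Moreover,
\[|A_p\rho_p^n-\theta^2|\le2\sigma^n+|t_n(p)-t_n(p_u)|.\]
Letting $p\uparrow p_u$ and then $n\to\infty$, we find that $A_p\to\theta^2$. Finally, for $n=\lfloor t/(1-\rho_p)\rfloor$ we have $\rho_p^n\to e^{-t}$ and $\sigma^n\to0$. So the limit follows from Theorem \ref{thm:general main} (\ref{item:expansion}).
\end{proof}

\section{Cospectral radius and contacts between infinite clusters}\label{sec:rate}

In this section we prove Theorem \ref{thm:rate}. Throughout, $\nu$ defines simple random walk, $J\subseteq(p_c,1)$ is compact, and $p\in J$. We write $\kappa=\kappa_p$ and $\gamma=1-\rho_p$. Constants may depend on $\cG$ and $J$, but not on $p$. We need two results from the literature.

\begin{thm}[Hermon--Hutchcroft \cite{HH}]\label{thm:HH}
On a nonamenable transitive graph, for every $p>p_c$ there is a $c_p>0$ with $\P_p(n\le|K_o|<\infty)\le e^{-c_pn}$ for all $n\ge1$.
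\end{thm}

A cluster with $n$ vertices is determined by the states of at most $dn$ edges. So changing $p$ to $p'$ multiplies $\P_p(|K_o|=n)$ by at most $\max(\frac{p'}p,\frac{1-p'}{1-p})^{dn}$. By compactness, there is a $c_1>0$ with
\begin{equation}\label{eqn:HH}
\P_p(|K_o|=n)\le e^{-2c_1n}\quad\text{for all }p\in J,\ n\ge1.
\end{equation}

\begin{thm}[Boucheron--Bousquet--Lugosi--Massart, Theorem 2 of \cite{BBLM}]\label{thm:BBLM}
Let $F$ be a bounded function of finitely many independent random variables, and let $F_i$ be obtained by resampling the $i$th one. Let $U$ be the conditional expectation of $\sum_i(F_i-F)_+^2$ given the original variables. Then $\|(\E F-F)_+\|_k^2\le3k\|U\|_{k/2}$ for all $k\ge2$.
\end{thm}

\subsection{The lower bound}
Given $L>0$, call a vertex $v$ \emph{thick} if $|W|\le L|\partial_\omega W|$ for every finite set $W\ni v$ which induces a connected subgraph of $\omega$. Here $\partial_\omega W$ is the set of open edges with exactly one endpoint in $W$. The estimate in (\ref{item:thin}) below uses the counting argument from Pete's appendix to \cite{CPP}.

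\begin{lem}\label{lem:thick}
The thick vertices have the following properties.
\begin{enumerate}[(i)]
\item For every nonnegative $h\in\ell^1(V)$, we have $\sum_{v\text{ thick}}h(v)\le L\sum_{\{u,v\}\in\omega}|h(u)-h(v)|$. \label{item:Sobolev}
\item There are $L_0,C_1$ so that $\P_p(|K_o|=\infty,\ o\text{ is not thick})\le C_1e^{-c_1L}$ for all $L\ge L_0$. \label{item:thin}
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item:Sobolev}): Splitting a finite set $W$ into the components of the open subgraph it induces, we see that $W$ has at most $L|\partial_\omega W|$ thick vertices. Apply this to $W=\{h>t\}$ and integrate over $t>0$.

(\ref{item:thin}): On this event there is a finite $W\ni o$ which is connected in $\omega$ and has $1\le|\partial_\omega W|<|W|/L$. Closing the edges of $\partial_\omega W$ makes $W$ the cluster of $o$. So the probability is at most
\[\sum_{n>L}\P_p(|K_o|=n)\sum_{j\le n/L}\binom{dn}{j}\Big(\frac p{1-p}\Big)^j.\]
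For $s\in(0,1)$, the inner sum is at most $s^{-n/L}(1+\frac{sp}{1-p})^{dn}$. Taking $s$ small and then $L_0$ large makes this at most $e^{c_1n}$. Now apply \eqref{eqn:HH}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:rate}]
We may assume that $\kappa>0$ and $\rho_p>\sigma$. Let $\psi$ be the eigenvector from Corollary \ref{cor:one eigenvalue}, so that $\cE(\psi)=\gamma$. We first show that $\psi$ selects one cluster at most vertices, and then that a vertex in an infinite cluster usually selects its own cluster.

Since $\psi=\rho_p^{-1}\pi_Y(\nu)\psi$, it is fixed by the stabilizer of $o$. So we may define $\psi^v=\pi_Y(g)\psi$, where $go=v$. Set $a_v=N_{\psi^v}$. Call $v$ \emph{decided} if $a_v(\omega)\ge\frac12$ and there is a cluster $C(v)$, necessarily unique, with $\psi^v(\omega,C(v))^2\ge\frac34a_v(\omega)^2$. Call an edge $\{u,v\}$ \emph{regular} if $u,v$ are decided and $C(u)=C(v)$. Note that \eqref{eqn:two gaps} holds with $\delta=1-\rho_0$.

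\emph{Claim: the probability $\eta$ that $\{o,X_1\}$ is not regular is at most $152\gamma/\delta$.}

Since $a_o$ is a nonnegative unit vector, $\|a_o-1\|^2\le2\Var(a_o)\le2\gamma/\delta$. Thus $\P_p(a_o<\frac12)\le8\gamma/\delta$. If $a_o\ge\frac12$ and $o$ is not decided, then
\[\|(\psi\odot\psi)_\omega\|^2=a_o^2-a_o^{-2}\sum_C\psi(\omega,C)^4\ge a_o^2-\max_C\psi(\omega,C)^2\ge\frac1{16}.\]
As $\|\psi\odot\psi\|^2\le2\gamma/\delta$ by \eqref{eqn:energy}, this has probability at most $32\gamma/\delta$. So each vertex is undecided with probability at most $40\gamma/\delta$. If $u,v$ are decided with $C(u)\ne C(v)$ and $a_u\ge a_v$, then evaluating at $C(u)$ gives
\[\|\psi^u_\omega-\psi^v_\omega\|\ge\frac{\sqrt3-1}{2}a_u\ge\frac16.\]
Since $\E\|\psi^o_\omega-\psi^{X_1}_\omega\|^2=2\gamma$, this happens for $\{o,X_1\}$ with probability at most $72\gamma$. Adding these bounds proves the claim.

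Let $B$ be the set of decided vertices $v$ such that $K_v$ is infinite and $C(v)\ne K_v$. A regular edge joining distinct infinite clusters has an endpoint in $B$, so
\begin{equation}\label{eqn:kappa}
\kappa\le\eta+2\P_p(o\in B).
\end{equation}
For $v\in B$ we have a point $z(v)=(\omega,K_v,C(v))$ of $Y^{(2)}$. Using the Reiter family of Proposition \ref{prop:pairs}, set $h^n_x(v)=m^n_{v,z(v)}(x)$ for $v\in B$, and $h^n_x(v)=0$ for $v\notin B$. By the mass-transport principle, $\E\sum_vh^n_o(v)=\P_p(o\in B)$. So $h^n_o\in\ell^1(V)$ almost surely. Apply Lemma \ref{lem:thick} (\ref{item:Sobolev}) to $h^n_o$, take expectations, and use the mass-transport principle on both sides. This gives
\[\P_p(o\in B,\ o\text{ is thick})\le\frac L2\,\E\sum_{v:\{o,v\}\in\omega}\ \sum_{x\in V}|h^n_x(o)-h^n_x(v)|.\]
The sum over $x$ is always at most $2$. If $\{o,v\}$ is open and regular, then either $o,v\notin B$, or $o,v\in B$ and $z(o)=z(v)$. In both cases the sum over $x$ tends to $0$ as $n\to\infty$. Hence $\P_p(o\in B,\ o\text{ is thick})\le Ld\eta$.

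Combining this with the claim, \eqref{eqn:kappa} and Lemma \ref{lem:thick} (\ref{item:thin}), we find a $C_2\ge1$ with
\[\kappa\le C_2(L\gamma+e^{-c_1L})\quad\text{for all }L\ge L_0.\]
For $L=L_0+c_1^{-1}\log(2C_2/\kappa)$ we obtain $\kappa\le2C_2L\gamma$. Since $L$ is at most a constant times $\log(2/\kappa)$, this is the desired bound.
\end{proof}

\subsection{The upper bound}
Write $B(v,\ell)$ for the ball of radius $\ell$ about $v$ in $\cG$.

\begin{lem}\label{lem:balls}
There are constants $M>1$ and $D_k$, for $k\ge2$, such that for all integers $\ell\ge0$:
\begin{enumerate}[(i)]
\item $\P_p(\text{no infinite cluster meets }B(o,\ell))\le D_k\rho_0^{k\ell}$, \label{item:none}
\item $\P_p(\text{two distinct infinite clusters meet }B(o,\ell))\le M^\ell\kappa$. \label{item:two}
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item:none}): Let $\alpha$ be the law of $X_\ell$, so that $\sum_v\alpha(v)^2\le\rho_0^{2\ell}$. Set $F(\omega)=\alpha(\{v:|K_v|=\infty\})$. This function is increasing, has mean $\theta(p)$, and vanishes on the event in question. Opening an edge changes $F$ only if the edge joins a finite cluster $C$ to an infinite one, and then $F$ increases by $\alpha(C)$. Therefore
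\[\sum_{e\in E}(F(\omega\cup\{e\})-F(\omega))^2\le d\sum_{C\text{ finite}}|C|\,\alpha(C)^2\le d\sum_{v\in V}\alpha(v)^2|K_v|^21_{|K_v|<\infty}.\]
By \eqref{eqn:HH} and Minkowski's inequality, the $L^{k/2}$-norm of the right side is at most $D'_k\rho_0^{2\ell}$ for some constant $D_k'$.

Apply Theorem \ref{thm:BBLM} conditionally on the edges outside a finite set, and let this set increase to $E$. By the zero-one law the conditional mean of $F$ converges to $\theta(p)$. So $\|(\theta(p)-F)_+\|_k^2\le3kD'_k\rho_0^{2\ell}$. Since $\theta$ is bounded below on $J$, Markov's inequality gives the bound.

(\ref{item:two}): Fix $u,v\in B(o,\ell)$ and a path of length at most $2\ell$ between them. If $u,v$ are in distinct infinite clusters, open the edges of the path one at a time, stopping just before the edge which would connect $u$ to $v$. The endpoints of that edge then lie in distinct infinite clusters. For any fixed edge the latter event has probability at most $d\kappa$, and opening $j$ fixed edges increases probabilities by a factor of at most $p^{-j}$. So $u,v$ lie in distinct infinite clusters with probability at most $2\ell p^{-2\ell}d\kappa$. Now sum over $u$ and $v$.
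\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:rate}]
Let $f(\omega,C)=1$ if $C$ is the only infinite cluster meeting $B(o,\ell+1)$, and let $f(\omega,C)=0$ otherwise. Then $\|f\|\le1$. Suppose that an infinite cluster meets $B(o,\ell)$, and that no other infinite cluster meets $B(o,\ell+2)$. Then it is the only infinite cluster meeting $B(v,\ell+1)$, for each $v\in B(o,1)$. By Lemma \ref{lem:balls},
\[\gamma\le1-\ip{\pi_Y(\nu)f,f}\le D_k\rho_0^{k\ell}+M^{\ell+2}\kappa.\]
If $\kappa=0$, let $\ell\to\infty$. Otherwise choose $k$ with $\rho_0^k\le M^{-1/\varepsilon}$, and set $\ell=\lfloor\varepsilon\log_M(1/\kappa)\rfloor$. Then $\gamma\le D_kM^{1/\varepsilon}\kappa+M^2\kappa^{1-\varepsilon}$.
\end{proof}

\section{Spectral gap for the free Potts state}\label{sec:Potts}

We close with the proof of Corollary \ref{cor:Potts}. Let $\mu$ be an invariant percolation and $q\ge2$ an integer. Sample $\omega$ from $\mu$, give each cluster $C$ an independent uniform color $s(C)\in\Z/q\Z$, and give each vertex the color of its cluster. Let $\Sigma$ be $(\Z/q\Z)^V$ with the resulting invariant measure.

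\begin{thm}\label{thm:color}
Let $\mu$ be an insertion tolerant invariant percolation, let $\nu$ be symmetric and generating, and suppose that $\|\pi^0_\Omega(\nu)\|<1$. If there is almost surely exactly one infinite cluster, then $\Gamma\actson\Sigma$ is not ergodic. Otherwise $\|\pi^0_\Sigma(\nu)\|<1$.
\end{thm}

\begin{proof}
The function $\chi=\exp(2\pi i\,s(K_o)/q)$ on $\Sigma$ has mean zero, and
\[\ip{\pi_\Sigma(\nu)^n\chi,\chi}=\P(o\conn X_n).\]
If there is exactly one infinite cluster, then this has a positive limit by Theorem \ref{thm:general main}. So $\pi^0_\Sigma(\nu)$ has eigenvalue $1$, and the action is not ergodic.

Now suppose that there is not exactly one infinite cluster. Let $Z$ be the bundle whose fiber over $\omega$ consists of the finitely supported maps $j\colon Y_\omega\to\Z/q\Z$. For fixed $\omega$, the characters $\prod_C\exp(2\pi i\,j(C)s(C)/q)$ form an orthonormal basis for the square integrable functions of the colors. So the Koopman representation of the joint law of $(\omega,s)$ is $\pi_Z$. Splitting $Z$ according to the size of the support of $j$, we see that $\pi^0_\Sigma$ embeds in
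\[\pi^0_\Omega\oplus\pi_Y^{\oplus(q-1)}\oplus\pi_{Z'},\]
where $Z'$ consists of the maps supported on at least two clusters. The first summand has $\|\pi^0_\Omega(\nu)\|<1$ by hypothesis, and the second has $\|\pi_Y(\nu)\|<1$ by Theorem \ref{thm:general main}. For the third, average the Reiter family of Proposition \ref{prop:pairs} over the ordered pairs of distinct clusters in the support of $j$. This gives a Reiter family on $Z'$, so $\|\pi_{Z'}(\nu)\|\le\rho_0<1$ by Lemma \ref{lem:tempered}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Potts}]
The free Potts state at inverse temperature $\beta$ is $\Sigma$, where $\mu$ is the free random-cluster measure with cluster weight $q$ and edge parameter $1-e^{-\beta}$. This measure is insertion tolerant, and the construction in \cite{HJL} realizes it as an equivariant factor of independent, identically distributed edge labels. So the result follows from Corollary \ref{cor:iid} and Theorem \ref{thm:color}.
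\end{proof}

\begin{thebibliography}{99}

\bibitem{AFH} M. Ab\'ert, M. Fr\k{a}czyk, and B. Hayes, \emph{Co-spectral radius for countable equivalence relations}, Ergodic Theory Dynam. Systems \textbf{44} (2024); arXiv:2205.06692.

\bibitem{AD} C. Anantharaman-Delaroche, \emph{On spectral characterizations of amenability}, Israel J. Math. \textbf{137} (2003).

\bibitem{BeKa} B. Bekka and M. Kalantar, \emph{Quasi-regular representations of discrete groups and associated $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres, and O. Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem{BS96} I. Benjamini and O. Schramm, \emph{Percolation beyond $\Z^d$, many questions and a few answers}, Electron. Comm. Probab. \textbf{1} (1996).

\bibitem{BS01} I. Benjamini and O. Schramm, \emph{Percolation in the hyperbolic plane}, J. Amer. Math. Soc. \textbf{14} (2001).

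\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi, and P. Massart, \emph{Moment inequalities for functions of independent random variables}, Ann. Probab. \textbf{33} (2005).

\bibitem{BK} R. M. Burton and M. Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. \textbf{121} (1989).

\bibitem{CPP} D. Chen and Y. Peres, with an appendix by G. Pete, \emph{Anchored expansion, percolation and speed}, Ann. Probab. \textbf{32} (2004).

\bibitem{DG} Y. Derriennic and Y. Guivarc'h, \emph{Th\'eor\`eme de renouvellement pour les groupes non moyennables}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{277} (1973).

\bibitem{GL} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009).

\bibitem{GKN} A. Gandolfi, M. Keane, and C. M. Newman, \emph{Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses}, Probab. Theory Related Fields \textbf{92} (1992).

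\bibitem{HJL} O. H\"aggstr\"om, J. Jonasson, and R. Lyons, \emph{Coupling and Bernoullicity in random-cluster and Potts models}, Bernoulli \textbf{8} (2002).

\bibitem{HaPe} O. H\"aggstr\"om and Y. Peres, \emph{Monotonicity of uniqueness for percolation on Cayley graphs: all infinite clusters are born simultaneously}, Probab. Theory Related Fields \textbf{113} (1999).

\bibitem{Hayes} B. Hayes, \emph{Coamenability and cospectral radius for orbit equivalence relations}, arXiv preprint (2024).

\bibitem{HH} J. Hermon and T. Hutchcroft, \emph{Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution}, Invent. Math. \textbf{224} (2021).

\bibitem{Hut} T. Hutchcroft, \emph{Continuity of the Ising phase transition on nonamenable groups}, arXiv:2007.15625.

\bibitem{HP} T. Hutchcroft and M. Pan, \emph{Percolation at the uniqueness threshold via subgroup relativization}, arXiv:2409.12283.

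\bibitem{Kesten} H. Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959).

\bibitem{Kozma} G. Kozma, \emph{Percolation on a product of two trees}, Ann. Probab. \textbf{39} (2011).

\bibitem{Kuhn} G. Kuhn, \emph{Amenable actions and weak containment of certain representations of discrete groups}, Proc. Amer. Math. Soc. \textbf{122} (1994).

\bibitem{LS} R. Lyons and O. Schramm, \emph{Indistinguishability of percolation clusters}, Ann. Probab. \textbf{27} (1999).

\bibitem{OAI} OpenAI, \emph{Nonuniqueness of percolation on nonamenable quasi-transitive graphs}, preprint (2026), github.com/openai/math.

\bibitem{Peres} Y. Peres, \emph{Percolation on nonamenable products at the uniqueness threshold}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000).

\bibitem{SW} P. M. Soardi and W. Woess, \emph{Amenability, unimodularity, and the spectral radius of random walks on infinite graphs}, Math. Z. \textbf{205} (1990).

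\bibitem{Timar} \'A. Tim\'ar, \emph{Neighboring clusters in Bernoulli percolation}, Ann. Probab. \textbf{34} (2006); arXiv:math/0702873.

\bibitem{Zimmer} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
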